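\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\clip}{clip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title{A Complexity Analysis of Dynkin Games and of\\ Deep Neural Networks for Double Obstacle Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two-player zero-sum stopping games are free of the curse of dimensionality. Given only a simulator of the underlying process, the value of a game with $T$ dates and bounded payoffs can be computed to accuracy $\epsilon$ at a cost polynomial in $T$ and $1/\epsilon$. The exponent is universal, and no regularity of the process or the payoffs is required. The algorithm replaces the game by reduced games with fewer and fewer dates. Emulating it yields ReLU neural networks of size polynomial in $d$ and $1/\epsilon$ that uniformly approximate solutions of parabolic double obstacle problems in $d$ dimensions. Game options and optimal switching between two modes are covered as examples.
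\end{abstract}

\section{Introduction}

This paper concerns the cost of solving stopping games whose state space is too large to be discretized. In such a game, two players watch a random process, and either of them may end the game at any date. One player then pays the other an amount that depends on the state and on who stopped \cite{Dynkin}. Contracts that the holder may exercise and the issuer may cancel have this form \cite{Kifer}. So do decisions to open and close a production facility \cite{HJ}.

The two generic solution methods are both exponential. Dynamic programming on a grid is exponential in the dimension, and nested simulation is exponential in the number of dates. Fixing the number of dates does not help in continuous time, where this number has to grow with the accuracy and the dimension. To our knowledge, it has been open whether both exponential dependences can be avoided for games, even at a fixed accuracy. The same holds for the question whether deep neural networks (DNNs) of polynomial size can represent the value function.

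We answer both questions affirmatively. The idea of emulating a solver by a network follows the analysis of parametric PDEs by Kutyniok, Petersen, Raslan, and Schneider \cite{KPRS}. They replace a large discretization by a small reduced problem, solve that problem by a rapidly converging scheme, and let a network emulate the resulting algorithm. In their work, the reduced problem comes from a low-dimensional subspace. We have no such subspace, and reduce \emph{time} instead. A short random list of dates takes the place of the reduced basis.

\subsection{Stopping Games and Double Obstacle Problems}

Suppose that the maximizer receives $g$ if she stops first, and that the minimizer pays $h\ge g$ if he stops first. In discrete time, the value of this \emph{Dynkin game} satisfies
\begin{equation}\label{eq:dp}
V_T=g_T,\qquad V_t=\max\big\{g_t,\min\{\E_tV_{t+1},h_t\}\big\}.
\end{equation}
For a diffusion with generator $\mathcal L$, the corresponding value in continuous time is the probabilistic solution of the double obstacle problem
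\begin{equation}\label{eq:pde}
\min\big\{\mathcal V-g,\ \max\{-\partial_t\mathcal V-\mathcal L\mathcal V,\ \mathcal V-h\}\big\}=0,
\end{equation}
see \cite{CK,HH}. The recursion \eqref{eq:dp} nests $T$ conditional expectations, and it is not a strict contraction. Unlike the recursion for a single player, it is also neither convex nor concave.

\subsection{Our Contribution}

\subsubsection{Complexity and Approximation Results}

Theorem \ref{thm:main} provides a Monte Carlo estimator of $V_0$ with root mean square error $\epsilon$ and worst-case cost $C(T/\epsilon)^C$, for an absolute constant $C$. The payoffs are arbitrary measurable functions of the history with values in $[0,1]$. The same bound holds for executing $\epsilon$-optimal strategies (Corollary \ref{cor:strat}).

Theorem \ref{thm:nn} concerns \eqref{eq:pde}. If the coefficients and obstacles are Lipschitz and are approximated by small networks, then the solution is approximated uniformly on a cube by a ReLU network of size polynomial in the dimension and the inverse accuracy. No ellipticity is assumed, and the obstacles may touch.

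The exponents that our proofs give are astronomically large. The results determine the complexity class of the problem and do not provide a practical method.

\subsubsection{Simplified Presentation of the Argument}

Suppose that we aim at accuracy $\delta$ and can already estimate values to the coarser accuracy $\Delta\approx q\delta$. Consider a game with $m$ dates whose payoffs range over an interval of length $R$. We suppress fixed powers of $q$ in this outline.

\begin{enumerate}
\item We \emph{narrow} the game. Moving both obstacles to within $\Delta$ of the value does not change the value, and the coarse estimator tells us where to move them.
\item We \emph{thin} the dates. They are grouped into blocks of length $b$, and a martingale is subtracted in each block. A player can skip a date if an equally good offer is likely to return before the opponent can do harm. We keep a date with a probability governed by the expected harm.
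\item Harm requires the value to cross an interval. The value may oscillate wildly in general, but it is a submartingale until the maximizer stops. Doob's crossing inequalities then show that only about $m/b+bR/\Delta$ kept dates matter to her. The same applies to the minimizer.
\item We \emph{recenter} the payoffs by subtracting their martingale part. If they still move by much more than $\Delta\sqrt m$, then with high probability one player has already missed a gain of order $\Delta$, and the game can be cut off.
\item Together, these steps turn a game with $q^{96}$ dates into one with $q^{84}$ dates. We repeat them with $q^{7/8}$ in place of $q$ until a game of constant size is left. The overheads multiply to a fixed power of $q$. Coarse estimates are always computed in the \emph{original} game, so their costs add and do not multiply. The total cost $Q$ satisfies
\[
Q(\delta)\le \mathrm{poly}(T/\delta)+\sum\nolimits_i \mathrm{poly}(q_i)\,Q(q_i\delta),
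\]
which has a polynomial solution.
\item Finally, we fix the random bits and emulate the algorithm by a ReLU network.
\end{enumerate}

\subsection{Potential Impact and Extensions}

\begin{itemize}
\item \emph{Theoretical foundation:} Error estimates for deep solvers contain a best approximation error. Theorem \ref{thm:nn} shows that polynomial size makes this error small for two obstacles in continuous time. Training is not analyzed here.
\item \emph{Parametric problems:} Parameters can be treated as state variables without dynamics. The network size is therefore also polynomial in the number of parameters.
\item \emph{Other recursions:} We do not know whether Theorem \ref{thm:main} extends to switching between three modes, or to arbitrary nonexpansive nonlinearities in \eqref{eq:dp}.
\end{itemize}

\subsection{Related Work}

\subsubsection{Simulation Methods}

Nested simulation for stopping problems goes back to \cite{BG}. Its multilevel versions \cite{MUSE,SW} have a nearly optimal dependence on $\epsilon$ for fixed $T$, with constants that are exponential in $T$. The closest earlier result is due to Chen and Goldberg \cite{CG}. It treats a single player under the same type of simulator access, at cost $\exp(O(\epsilon^{-2}))\,T^{O(1/\epsilon)}$. Their expansion rests on the upper bound given by the pathwise maximum, which is specific to one player.

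Subtracting martingales from payoffs is the idea behind the dual methods of \cite{DK,Rogers,HK}. It is iterated in \cite{CG} and applied to games in \cite{KKS}. Making many calls to coarse estimators and few calls to fine ones is the principle of multilevel Monte Carlo and multilevel Picard methods \cite{Giles,EHJK}.

\subsubsection{Neural Networks and High-Dimensional Problems}

Polynomial size bounds are known for linear and semilinear parabolic equations \cite{GHJW,HJKN}. Gonon \cite{Gonon} obtains $L^2$ bounds for a single player and a fixed number of dates, on which the constants and exponents may depend. Reisinger and Zhang \cite{RZ} treat games in which the controls change at finitely many prescribed times. A recent error analysis of deep solvers for reflected equations is \cite{HZ}. Our passage from an algorithm to a network combines known devices: derandomization \cite{Adleman}, emulation of Boolean circuits \cite{VRPS}, and medians over shifted grids \cite{LSYZ}.

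\subsection{Outline}

Section \ref{sec:games} introduces the setting and reduced games. Section \ref{sec:calc} develops the operations on reduced games. The main theorems and two examples are in Section \ref{sec:main}, and Section \ref{sec:disc} discusses the bounds. The proofs are collected in the appendices.

\subsection{Notation}

For $l\le u$, let $\clip(z;l,u)=\max\{l,\min\{z,u\}\}$. This map is nondecreasing in each argument and $1$-Lipschitz for the maximum norm on $(z,l,u)$. We write $\|\cdot\|$ for the $L^2$ norm of a random variable and $\E_t$ for conditioning on $\F_t$, with $\E_{-1}=\E$. Doob's inequality $\|\max_t|\E_t\Gamma|\|\le2\|\Gamma\|$ is used without comment. A \emph{dyadic power} is a number $2^k$ with $k\in\mathbb Z$. A ReLU network $\Phi$ alternates affine maps with the componentwise map $z\mapsto z^+=\max\{z,0\}$, and $M(\Phi)$ is its number of nonzero weights and biases.

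\section{Dynkin Games and Reduced Games}\label{sec:games}

\subsection{The Simulation Model}

\begin{assumption}\label{ass:sim}
A process $X_0,\dots,X_T$ on a standard Borel space is given by measurable transition kernels. For every history $\x=(x_0,\dots,x_t)$ with $t<T$, a simulator draws an independent sample of the next state. We can evaluate measurable payoffs $0\le g(\x)\le h(\x)\le1$, and $g=h$ at date $T$.
\end{assumption}

The recursion \eqref{eq:dp} defines $V(\x)$ for every history. A call to the simulator, an evaluation of a payoff, a fair coin, and an elementary operation each cost one unit. Histories are passed by reference. A \emph{$\delta$-estimator} is a randomized algorithm $\mathcal A$ with $\|\mathcal A(\x)-V(\x)\|\le\delta$ for every $\x$.

\subsection{Corridors and Their Values}

A \emph{corridor} is a pair of bounded processes $L_t\le U_t$, $0\le t\le m$, adapted to a filtration $(\F_t)$. A \emph{terminal payoff} is an $\F_m$-measurable $\theta\in[L_m,U_m]$. Its \emph{value process} is
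\[
W^\theta_m=\theta,\qquad W^\theta_t=\clip(\E_tW^\theta_{t+1};L_t,U_t).
\]
The \emph{lower} and \emph{upper values} $W^-\le W^+$ belong to $\theta=L_m$ and $\theta=U_m$. For stopping times $\tau,\sigma\le m$, the payoff is
\[
J(\tau,\sigma)=L_\tau\one_{\tau\le\sigma,\,\tau<m}+U_\sigma\one_{\sigma<\tau}+\theta\one_{\tau=\sigma=m}.
\]
We use two classical facts \cite[Chapter VI]{Neveu}, for $W=W^\theta$ and any starting date $s$.
\begin{itemize}
\item Let $\tau$ be the first date $t\ge s$ with $W_t=L_t$, or $m$ if there is none. Then $(W_{t\wedge\tau})_{t\ge s}$ is a submartingale. We call $\tau$ the \emph{maximizer's time}.
\item There is a stopping time $\sigma^*\ge s$ with $\E_sJ(\tau',\sigma^*)\le W_s$ for all $\tau'\ge s$. Hence any payoff that one strategy of the maximizer secures against all $\sigma$ bounds the value from below.
\end{itemize}
The reflection $(L,U,\theta)\mapsto(-U,-L,-\theta)$ maps $W$ to $-W$. Every statement about values therefore has a \emph{mirror statement}.

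\emph{Truncation} at a stopping time $\kappa$ gives the corridor $(L_{t\wedge\kappa},U_{t\wedge\kappa})$ with filtration $(\F_{t\wedge\kappa})$. With terminal payoff $W^\theta_\kappa$, its value process is $W^\theta_{t\wedge\kappa}$. Its lower value is the value of the game with $\theta=L_m$ in which the maximizer must stop by $\kappa$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(a)]
\item If the obstacles and terminal payoffs of two corridors differ by at most a random variable $\Gamma$, then their value processes differ by at most $\E_t\Gamma$ at date $t$.
\item Let $U-L\le\Delta$, and let $\tau$ be the maximizer's time for $W^-$ from date $0$. Write the Doob decomposition as $W^-_{t\wedge\tau}=W^-_0+Y_t+A_t$, with a martingale $Y$ and a nondecreasing process $A$. Truncation at $\kappa$ lowers $\E W^-_0$ by at most $\Delta\,\Pb(\kappa<\tau,\ A_\kappa<\Delta)$.
\end{enumerate}
\end{lemma}

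\subsection{Reduced Games}

A \emph{model} with $m$ steps consists of random records $\omega_0,\dots,\omega_m$ and a sampler. The sampler generates $\omega_0$, and generates $\omega_{t+1}$ with the correct conditional law from any given $\omega_0,\dots,\omega_t$. One run of the sampler is a \emph{step}, and $\F_t=\sigma(\omega_0,\dots,\omega_t)$. We will often attach fresh random data to $\omega_t$, with a law that depends only on the records up to $t$. This does not change conditional expectations of the earlier variables, and so it does not change value processes.

\begin{definition}\label{def:red}
Fix a history $\x$ and let $v=V(\x)$. A \emph{reduced game of type $(m,R,\Delta,\eta)$} is a model with $m$ steps whose record at date $t$ contains numbers $L_t\le U_t$, a history $\x_t$ of the original game, and an offset $o_t$. We require $\x_0=\x$, $o_0=0$, and, with $S_t=V(\x_t)-o_t$:
\begin{enumerate}[(R1)]
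\item $\|\max_t|W^\theta_t-S_t|\|\le\eta$ for some terminal payoff $\theta$;
\item $\E[W^+_0-W^-_0]\le\eta$;
\item $U_t-L_t\le\Delta$ for all $t$;
\item $a\le L_t\le U_t\le a+R$ for all $t$ and some $\F_0$-measurable $a$.
\end{enumerate}
\end{definition}

The algorithm knows neither $S$ nor $\theta$. Condition (R1) makes estimates of $V$ informative about the reduced game. Condition (R2) says that the unknown terminal payoff hardly matters at date $0$. Since $S_0=v$, the two conditions imply
\begin{equation}\label{eq:bias}
|\E W_0^--v|\le2\eta .
\end{equation}
All four parameters of a type can be increased. For $m$, this is done by repeating the last record.

\section{A Calculus of Reduced Games}\label{sec:calc}

Throughout this section, all parameters $m,m',b,R,R',\Delta,\eta,\delta,K$ are dyadic powers, $m,m',b,K\ge1$, and $\Lambda=\Delta/\eta$.

\subsection{Basic Operations}

Each of the next three propositions builds a new reduced game from an old one. In each case, one new step takes at most $(2mR/\eta)^{c_0}$ old steps, calls to the estimator (if one is used), and further operations. Here $c_0$ is an absolute constant.

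\begin{proposition}[Narrowing]\label{prop:narrow}
Let $\eta\le\Delta\le R$. From a reduced game of type $(m,R,R,\eta)$ and a $(\Delta/2)$-estimator, one obtains a reduced game of type $(m,R,\Delta,8\eta)$.
\end{proposition}

\begin{proposition}[Thinning]\label{prop:thin}
Let $2\eta\le\Delta\le R$, $b\le m$, $\lambda=1+\ln(2R/\eta)$, and
\[
m'\ge b+200\lambda\Lambda^3\Big(\frac mb+\frac{bR}{\Delta}\Big).
\]
From a reduced game of type $(m,R,\Delta,\eta)$, one obtains one of type $(m',R,\Delta,16\eta)$.
\end{proposition}

\begin{proposition}[Recentering]\label{prop:center}
Let $\eta\le\Delta\le R$ and $R'\ge12\Delta\sqrt{m\Lambda}$. From a reduced game of type $(m,R,\Delta,\eta)$, one obtains one of type $(m,R',\Delta,4\eta)$.
\end{proposition}

Very small games are solved by the random tree method of \cite{BG}.

\begin{proposition}\label{prop:tree}
Given a reduced game of type $(m,R,R,\eta)$ with $\eta\le R$, and $K\ge2$, one can estimate $v$ with root mean square error at most $2\eta+(m+2)R/\sqrt K$, using $O(K^{m+1})$ steps and operations.
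\end{proposition}

\subsection{The Reduction Step}

Call a reduced game \emph{$(q,\delta)$-small} if it has type $(q^{96},q^{56}\delta,q^{56}\delta,\delta/q)$.

\begin{theorem}\label{thm:step}
There is an absolute constant $c\ge1$ with the following property. Let $q=2^k$ with $k\ge72$, and let $q'=2^{\lceil7k/8\rceil}$. From a $(q,\delta)$-small game and a $(q\delta)$-estimator, one obtains a $(q',\delta)$-small game. Each of its steps takes at most $q^c$ old steps, calls to the estimator, and further operations.
\end{theorem}

\section{Fast Solvers and Neural Networks for Dynkin Games}\label{sec:main}

\subsection{Determining the Value}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, under Assumption \ref{ass:sim} and for every $\epsilon\in(0,1)$, there is an $\epsilon$-estimator with worst-case cost at most $C(T/\epsilon)^C$. If $g$ and $h$ take values in $2^{-n}\mathbb Z$, then the numbers it computes have bit length polynomial in $n$, $T$, and $1/\epsilon$.
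\end{theorem}

\begin{corollary}\label{cor:strat}
Each player has a randomized stopping rule that guarantees the value up to $\epsilon$ against every opponent, at a total cost polynomial in $T$ and $1/\epsilon$.
\end{corollary}

We turn to continuous time. Let $X$ solve $dX_t=\mu(X_t)\,dt+\Sigma(X_t)\,dB_t$ with $X_0=x\in\R^d$, where $B$ is a $d$-dimensional Brownian motion. For obstacles $g\le h$ from $[0,1]\times\R^d$ to $[0,1]$, set
\[
\mathcal V(x)=\sup_\tau\inf_\sigma\E\big[g(\tau,X_\tau)\one_{\tau\le\sigma}+h(\sigma,X_\sigma)\one_{\sigma<\tau}\big],
\]
where $\tau$ and $\sigma$ range over Brownian stopping times with values in $[0,1]$.

\begin{assumption}\label{ass:nn}
For a constant $\alpha\ge1$, the following hold.
\begin{enumerate}[(i)]
\item The maps $\mu$ and $\Sigma$ are $\alpha$-Lipschitz for the Euclidean and Frobenius norms, and $|\mu(0)|+\|\Sigma(0)\|_F\le\alpha d^\alpha$. The obstacles are $\alpha d^\alpha$-Lipschitz in $(t,x)$.
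\item For every $\gamma\in(0,1)$, each of $\mu,\Sigma,g,h$ is approximated within $\gamma$, uniformly for $x\in[-1/\gamma,1/\gamma]^d$ and $t\in[0,1]$, by a ReLU network with at most $\alpha(d/\gamma)^\alpha$ nonzero weights and biases. These have modulus at most $2^{\alpha(d/\gamma)^\alpha}$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:nn}
Under Assumption \ref{ass:nn}, there is a constant $C$ depending only on $\alpha$ such that, for every $\epsilon\in(0,1)$, some ReLU network $\Phi$ satisfies
\[
\sup_{x\in[-1,1]^d}|\mathcal V(x)-\Phi(x)|\le\epsilon
\qquad\text{and}\qquad M(\Phi)\le C(d/\epsilon)^C .
\]
\end{theorem}

\subsection{Examples}

\subsubsection{Example I: Game Options}

Consider $d$ correlated Black--Scholes assets with bounded volatilities and zero interest rate. The coefficients $\mu=0$ and $\Sigma$ are linear. Let $g=\clip(k-\frac1d\sum_ix_i;0,k)$ be the payoff of a basket put. Let $h=g+p$, where $p\ge0$ is the issuer's penalty for cancelling and $k+p\le1$. All data are exactly represented by small ReLU networks, so Theorem \ref{thm:nn} applies to the price of this game option \cite{Kifer}.

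\subsubsection{Example II: Optimal Switching Between Two Modes}

A facility earns $\psi^i_t\in[0,1]$ in mode $i\in\{0,1\}$, and leaving mode $i$ costs $c^i_t\in[0,1]$. These quantities are functions of the history of a simulated process. There is no limit on the number of switches. The values satisfy $V_T^i=0$ and
\[
V^i_t=\max\{\psi^i_t+\E_tV^i_{t+1},\ \psi^{1-i}_t-c^i_t+\E_tV^{1-i}_{t+1}\}.
\]
As in \cite{HJ}, consider $D=V^1-V^0$ and $z_t=\psi^1_t-\psi^0_t+\E_tD_{t+1}$. Subtracting the two recursions gives
\[
D_t=\clip(z_t;-c^1_t,c^0_t),\qquad V^0_0=\E\sum_{t<T}\big(\psi^0_t+(z_t-c^0_t)^+\big).
\]
With $\Psi_t=\sum_{s<t}(\psi^1_s-\psi^0_s)$, the process $D+\Psi$ is the value of a Dynkin game with obstacles $\Psi-c^1$ and $\Psi+c^0$ and terminal payoff $\Psi_T$. After rescaling by $O(T)$, Theorem \ref{thm:main} estimates $D$ at any history. Averaging over simulated successors gives each $z_t$ to accuracy $\epsilon/(2T)$. Averaging the last sum over $O(T^2/\epsilon^2)$ paths then gives $V^0_0$ to accuracy $\epsilon$. The total cost is polynomial in $T$ and $1/\epsilon$.

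\section{Discussion: Dependence on the Dimension, Horizon, and Accuracy}\label{sec:disc}

\paragraph*{Dependence on $d$:} The state space enters Theorem \ref{thm:main} only through the cost of one simulator call and one evaluation of the payoffs. In Theorem \ref{thm:nn}, the dimension also determines the number of time steps. A bound of the form $T^{O(1/\epsilon)}$ would therefore give an exponent of $d$ that grows with $1/\epsilon$.

\paragraph*{Dependence on $T$:} Only the first reduction sees the original horizon. The last reduced game has a number of dates bounded by an absolute constant. Each of its steps is expensive, however, since it hides all the earlier reductions.

\paragraph*{Dependence on $\epsilon$:} The exponent has to absorb the constant cost of solving the last game by a random tree, and this is what makes it so large. We know no lower bound beyond the order $\epsilon^{-2}$ needed to estimate a single mean.

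\appendix

\section{Proofs of the Results from Sections \ref{sec:games} and \ref{sec:calc}}

\subsection{Proof of Lemma \ref{lem:basic}}

Part (a) follows by backward induction from the Lipschitz property of $\clip$. Here we use that an $\F_t$-measurable quantity bounded by $\Gamma$ is also bounded by $\E_t\Gamma$.

For (b), let the maximizer stop at $\tau\wedge\kappa$, and put $\rho=\tau\wedge\kappa\wedge\sigma$. The payoff is at least $W^-_\rho$ unless $\rho=\kappa<\tau$, in which case it is at least $W^-_\rho-\Delta$. Since $A\ge0$,
\[
J(\tau\wedge\kappa,\sigma)\ge W_0^-+Y_\rho-\Delta\one_{\kappa<\tau,\,A_\kappa<\Delta}.
\]
Taking expectations proves the claim. \qed

\subsection{Proof of Proposition \ref{prop:narrow}}

At date $t$, average $2m\Lambda^2$ independent runs of the estimator at $\x_t$ and subtract $o_t$. Call the result $\hat S_t$. The estimator has bias at most $\Delta/2$ and variance at most $\Delta^2/4$. Hence $|\hat S_t-S_t|\le\Delta/2+|\zeta_t|$ with $\E\zeta_t^2\le\eta^2/(8m)$, and so $\|\max_t|\zeta_t|\|\le\eta$. Define
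\[
L'_t=\clip(\hat S_t-\Delta/2;L_t,U_t),\qquad U'_t=\clip(\hat S_t+\Delta/2;L_t,U_t).
\]
This corridor satisfies (R3) and (R4).

Let $W=W^\theta$ be as in (R1), and put $\Gamma=\max_t|W_t-S_t|+\max_t|\zeta_t|$, so that $\|\Gamma\|\le2\eta$. Since $W_t\in[L_t,U_t]$, the distance from $W_t$ to $[L'_t,U'_t]$ is at most $\Gamma$. The corridor $L''=\min\{L',W\}$, $U''=\max\{U',W\}$ thus differs from $(L',U')$ by at most $\Gamma$. Moreover,
\[
L\le L''\le W\le U''\le U .
\]
These inequalities show that $W$ is also the value process of $(L'',U'')$ with terminal payoff $\theta$. By Lemma \ref{lem:basic}(a), the value process of $(L',U')$ with terminal payoff $\clip(\theta;L'_m,U'_m)$ is within $\E_t\Gamma$ of $W_t$. This gives (R1) with $5\eta$.

We have $W^-_t\le W_t\le U''_t$ and $W^-_t\le\max\{L''_t,\E_tW^-_{t+1}\}$. By backward induction, $W^-$ is at most the lower value of $(L'',U'')$. Together with the mirror statement and Lemma \ref{lem:basic}(a), this gives (R2) with $\eta+2\E\Gamma\le5\eta$. \qed

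\subsection{Proof of Proposition \ref{prop:thin}}

\paragraph*{Construction.} Call the multiples of $b$ \emph{block ends}, and put
\[
\beta(t)=b\lceil t/b\rceil,\qquad C_t=(L_t+U_t)/2,\qquad N_t=\E_tC_{\beta(t)}.
\]
The process $N$ is a martingale on each block $(t_0,t_0+b]$, where $t_0$ is a block end. Attach to date $t$ the mean $\hat N_t$ of $2mR^2/\eta^2$ independent conditional samples of $C_{\beta(t)}$. Let $(\G_t)$ be the filtration of these enriched records, and set
\[
\ell_t=\eta\big\lfloor(L_t-\hat N_t)/\eta\big\rfloor,\qquad u_t=\eta\big\lceil(U_t-\hat N_t)/\eta\big\rceil .
\]
The analysis uses the auxiliary corridor $\tilde L=N+\ell$, $\tilde U=N+u$. It differs from $(L,U)$ by at most $\Gamma=\eta+\max_t|\hat N_t-N_t|$. By (R3) and (R4),
\begin{equation}\label{eq:aux}
\|\Gamma\|\le2\eta,\qquad|\ell_t|,|u_t|\le R,\qquad u_t-\ell_t\le2\Delta .
\end{equation}
At a block end, $\hat N_t=N_t=C_t$. There we have $|\ell_t|,|u_t|\le\Delta$ and $[L_t,U_t]\subset[\tilde L_t,\tilde U_t]$.

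Let $u^\circ_r=\ell_r$ if $r$ is a block end, and $u^\circ_r=u_r$ otherwise. If $t$ is not a block end, the maximizer's \emph{harm} is
\[
d_t=\max\big\{(\ell_t-u^\circ_r)^+:\ t<r\le\beta(t),\ \ \ell_k<\ell_t\text{ for all }t<k<r\big\}.
\]
It is a multiple of $\eta$ in $[0,2R]$. The maximizer's \emph{test} at $t$ draws $K=2R/\eta$ independent continuations of the enriched records up to $\beta(t)$. For each of them, it computes $d_t$ and tosses a coin with success probability $d_t/(2R)$. The test passes if at least one coin succeeds. This has probability $1-(1-p_t)^K$, where $p_t=\E[d_t\mid\G_t]/(2R)$. The minimizer's test is the mirror image. All tests use fresh randomness, and from now on $\F_t$ includes their outcomes up to date $t$.

A date $t$ is \emph{kept} if it is a block end, if $\max\{|\ell_t|,|u_t|\}>4\Delta$, or if one of the two tests passes. Let $\kappa$ be the first block end at which at least $m'-b$ dates have been kept, or $m$ if there is none. At most $m'$ dates in $[0,\kappa]$ are kept.

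The new game visits these dates in order, with the old values of $L_t,U_t,\x_t,o_t$, and then repeats its last record. A new record contains all records since the previous kept date, of which there are at most $b$. The cost bound, (R3), and (R4) follow directly. The construction is symmetric under reflection.

\paragraph*{Step 1: Waiting for a kept date.} Fix a terminal payoff $\theta$ of the old game and a date $s$. Let $\tilde W$ and $\tilde J$ be the value process and the payoff of the auxiliary corridor with this $\theta$. Let $\tau$ be the maximizer's time for $\tilde W$ from $s$. Neither $\tilde W$ nor $\tau$ depends on the tests.

Let $\tau'$ be the first kept date $t\in[\tau,\beta(\tau)]$ with $\ell_t\ge\ell_\tau$, or $\beta(\tau)$ if there is none. Put
\[
D=\sum_{\tau\le t<\tau',\ \ell_t\ge\ell_\tau}d_t .
\]
We claim that $\E_{s-1}D\le\eta$. Let $H_t$ be the event that $\tau\le t<\beta(\tau)$, that $\ell_t\ge\ell_\tau$, and that no date $k\in[\tau,t)$ with $\ell_k\ge\ell_\tau$ is kept. The date $t$ occurs in $D$ exactly when $H_t$ holds and $t$ is not kept.

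Condition on all information before the tests at $t$. This determines $H_t$, and the event that $t$ is kept is then independent of $d_t$. Since $Kp(1-p)^K\le1-(1-p)^K$, the conditional expectations satisfy
\[
\E[d_t\one_{t\text{ not kept}}]\le2Rp_t(1-p_t)^K\le\eta\big(1-(1-p_t)^K\big)\le\eta\,\Pb(t\text{ kept}).
\]
The events $H_t\cap\{t\text{ kept}\}$ are disjoint, so summing over $t$ proves the claim.

Now let $\sigma\ge s$ and $\kappa'\ge s$ be stopping times, where $\kappa'$ takes values in the block ends. We show that
\begin{equation}\label{eq:path}
\tilde J(\tau'\wedge\kappa',\sigma)\ge\tilde W_{\tau\wedge\kappa'\wedge\sigma}+(N_{\tau'\wedge\sigma}-N_\tau)\one_{\tau\le\kappa'\wedge\sigma}-D-2\Delta\one_{\kappa'<\tau}.
\end{equation}
If $\sigma<\tau\wedge\kappa'$, the payoff is $\tilde U_\sigma\ge\tilde W_\sigma$. If $\kappa'<\tau$ and $\kappa'\le\sigma$, it is $\tilde L_{\kappa'}\ge\tilde W_{\kappa'}-2\Delta$.

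In the remaining case, $\tau\le\kappa'\wedge\sigma$, and hence $\tau'\le\beta(\tau)\le\kappa'$. For $\tau=m$, the payoff is $\tilde W_m$. For $\tau<m$, we have $\tilde W_\tau=N_\tau+\ell_\tau$, and the game ends at $r=\tau'\wedge\sigma$. If $\ell_r\ge\ell_\tau$, the payoff is at least $N_r+\ell_\tau$. Otherwise $r>\tau$, and either the minimizer stops at $r<\tau'$ or $r=\beta(\tau)$. The payoff is then at least $N_r+u^\circ_r$. The last date $t\in[\tau,r)$ with $\ell_t\ge\ell_\tau$ occurs in $D$ and satisfies $u^\circ_r\ge\ell_t-d_t\ge\ell_\tau-D$. This proves \eqref{eq:path}.

The second term on the right of \eqref{eq:path} has conditional mean zero, because $N$ is a martingale on the block of $\tau$. The first term is a stopped submartingale. We return to the corridor $(L,U)$ using $|J-\tilde J|\le\Gamma$ and Lemma \ref{lem:basic}(a), and obtain
\begin{equation}\label{eq:wait}
\E_{s-1}J(\tau'\wedge\kappa',\sigma)\ge\E_{s-1}\big[W^\theta_s-\eta-2\Gamma-2\Delta\one_{\kappa'<\tau}\big].
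\end{equation}

\paragraph*{Step 2: Condition (R1).} Take $\theta$ from (R1). Let $Z$ be the value process of the game with terminal payoff $\theta$ that is played on all kept dates in $[0,m]$. At a kept date $t<m$, we have $Z_t=\clip(z_t;L_t,U_t)$, where $z_t$ is the conditional mean of $Z$ at the next kept date.

The strategy $\tau'$ uses only kept dates. Hence \eqref{eq:wait}, with $s=t+1$ and $\kappa'=m$, and its mirror statement give $|z_t-\E_tW^\theta_{t+1}|\le\eta+2\E_t\Gamma$. The same bound follows for $|Z_t-W^\theta_t|$. The new game with terminal payoff $Z_\kappa$ has value process $Z$. It therefore satisfies (R1) with $\eta+\eta+4\|\Gamma\|\le10\eta$.

\paragraph*{Step 3: Counting the kept dates.} Take $\theta=L_m$ and $s=0$ in Step 1. We prove that
\begin{equation}\label{eq:count}
\E\,\#\{t<\tau:\ t\text{ kept}\}\le200\lambda\Lambda^2\big(m/b+bR/\Delta\big).
\end{equation}
Put $w=\tilde W-N$, so that $\ell\le w\le u$. By (R4) and \eqref{eq:aux}, all values of $\tilde W$ lie in $[a-R,a+2R]$. At most $m/b$ block ends precede $\tau$.

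Next, suppose that $\max\{|\ell_t|,|u_t|\}>4\Delta$. Then $|w_t|>2\Delta$, whereas $|w_{\beta(t)}|\le\Delta$. As $N$ is a martingale on the block, it follows that $|\E_t\tilde W_{\beta(t)}-\tilde W_t|>\Delta$. Let $A$ be the nondecreasing compensator of $\tilde W_{\cdot\wedge\tau}$, which satisfies $\E A_\tau\le3R$. On $\{t<\tau\}$,
\[
|\E_t\tilde W_{\beta(t)}-\tilde W_t|\le\E_t\big[A_{\beta(t)}-A_t+3R\,\one_{t<\tau<\beta(t)}\big].
\]
When we sum over $t$, each increment of $A$ is counted at most $b$ times, and at most $b$ of the indicators equal one. By Markov's inequality, the expected number of such dates before $\tau$ is at most $6bR/\Delta$.

It remains to count passed tests at dates with $|\ell_t|,|u_t|\le4\Delta$. The maximizer's test passes with conditional probability at most $Kp_t=\E[d_t\mid\G_t]/\eta$. We therefore have to bound the expected sum of $d_t/\eta$ over these dates $t<\tau$.

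Fix a block $(t_0,\beta]$, a level $y\in\eta\mathbb Z\cap[-4\Delta,4\Delta]$, and an integer $1\le j\le2R/\eta$. Let $t_1<\dots<t_n$ be the dates in $(t_0,\beta\wedge\tau)$ with $\ell_t=y$ and $d_t\ge j\eta$. Let $r_i$ attain the maximum in $d_{t_i}$.

For $i<n$, the definition of $d_{t_i}$ forces $r_i<t_{i+1}$. Moreover, $w_{t_i}\ge y$ and $w_{r_i}\le y-j\eta$. These are disjoint downcrossings of $[y-j\eta,y]$ by $w$. The last date $t_n$ gives one more downcrossing by time $\beta\wedge\tau$, unless $r_n=\beta$ or $\tau<r_n<\beta$. The first exception requires $j\eta\le y-\ell_\beta\le5\Delta$. If $n_\downarrow$ denotes the number of downcrossings in $(t_0,\beta\wedge\tau]$, we conclude that
\[
n\le n_\downarrow+\one_{j\le5\Lambda}+\one_{t_0<\tau<\beta}.
\]

The process $w_{t\wedge\tau}\one_{\tau>t_0}$, $t_0<t\le\beta$, is a submartingale. For a submartingale with final value $\xi$, Doob's crossing inequalities bound both the expected number of downcrossings of $[y-x,y]$ and that of upcrossings of $[y,y+x]$ by $\E(\xi-y)^+/x$. Here $|\xi|\le\Delta$ unless $t_0<\tau<\beta$, and $|\xi|\le R$ always. With $\pi=\Pb(t_0<\tau<\beta)$, we obtain
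\[
\E n\le\frac{5\Delta+5R\pi}{j\eta}+\one_{j\le5\Lambda}+\pi .
\]
The numbers $\pi$ sum to at most one over the blocks, and $\sum_j1/j\le\lambda$. Since $d_t/\eta=\sum_j\one_{d_t\ge j\eta}$, each level contributes at most $10\lambda\Lambda(m/b+R/\Delta)$ in total.

The minimizer's test is counted in the same way. We use the dates with $u_t=y$ and upcrossings of $[y,y+j\eta]$ by the same submartingale, and obtain the same bound. There are at most $9\Lambda$ levels, so the two tests contribute at most $180\lambda\Lambda^2(m/b+R/\Delta)$. Adding the three contributions proves \eqref{eq:count}.

\paragraph*{Step 4: Condition (R2).} If $\kappa<\tau$, then at least $m'-b$ dates before $\tau$ are kept. By \eqref{eq:count} and the choice of $m'$, this has probability at most $1/\Lambda$. Apply \eqref{eq:wait} with $s=0$, $\theta=L_m$, and $\kappa'=\kappa$. It shows that the expected lower value of the new game is at least
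\[
\E W^-_0-\eta-4\eta-2\Delta/\Lambda=\E W^-_0-7\eta .
\]
Together with the mirror statement, this gives (R2) with $15\eta$. \qed

\subsection{Proof of Proposition \ref{prop:center}}

Let $C_t=(L_t+U_t)/2$ and $e_t=(U_t-L_t)/2\le\Delta/2$. For any value process $W$, the difference $y=W-C$ satisfies
\begin{equation}\label{eq:y}
y_t=\clip(r_t+\E_ty_{t+1};-e_t,e_t),\qquad r_t=\clip(\E_tC_{t+1}-C_t;-\Delta,\Delta).
\end{equation}
Clipping the drift is harmless here, because $|\E_ty_{t+1}|+e_t\le\Delta$.

Attach to date $t$ the estimate $\hat r_t$ obtained by replacing $\E_tC_{t+1}$ with the mean of $m^2R^2/\eta^2$ conditional samples. Then $\Gamma=\sum_{t<m}|\hat r_t-r_t|$ satisfies $\|\Gamma\|\le\eta$. Define
\[
C'_t=C_0+\sum_{s<t}\hat r_s,\qquad L'=C'-e,\qquad U'=C'+e,\qquad o'=o+C-C'.
\]
The process $C'$ is predictable. If $W'$ is a value process of $(L',U')$, then $y'=W'-C'$ solves \eqref{eq:y} with $\hat r$ in place of $r$. If $y'_m=y_m$, backward induction gives $|y'_t-y_t|\le\E_t\Gamma$. With $S'_t=V(\x_t)-o'_t$, we have $W'-S'=W-S+y'-y$. Hence the new corridor satisfies (R1) and (R2) with $3\eta$.

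Now truncate at the first date $\kappa$ with $|C'_\kappa-C_0|\ge R'/4$, or at $m$ if there is none. Truncation preserves (R1) and (R3). Since $|\hat r_t|\le\Delta\le R'/12$, condition (R4) holds with $a=C_0-R'/2$.

For (R2), apply Lemma \ref{lem:basic}(b) to $(L',U')$, and let $y'$ belong to its lower value. As $C'$ is predictable, the martingale $Y$ has increments $y'_{t+1}-\E_ty'_{t+1}$ before $\tau$. Thus $\E Y_\kappa^2\le m\Delta^2/4$. On $\{\kappa<\tau,\ A_\kappa<\Delta\}$,
\[
|Y_\kappa|\ge|C'_\kappa-C_0|-|y'_\kappa-y'_0|-A_\kappa\ge R'/4-2\Delta\ge\Delta\sqrt{m\Lambda}.
\]
This event has probability at most $1/(4\Lambda)$ by Chebyshev's inequality. Truncation therefore lowers the expected lower value by at most $\eta/4$. With the mirror statement, (R2) holds with $4\eta$. \qed

\subsection{Proof of Proposition \ref{prop:tree}}

Put $\hat W_m=L_m$. For $t<m$, draw $K$ independent next records, compute $\hat W_{t+1}$ recursively for each, and clip their mean to $[L_t,U_t]$. By (R4), $W^-_{t+1}$ has conditional variance at most $R^2$. The triangle inequality gives
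\[
\|\hat W_t-W^-_t\|\le\|\hat W_{t+1}-W^-_{t+1}\|+R/\sqrt K .
\]
Return the mean of $K$ independent copies of $\hat W_0$. We have $\|W^-_0-v\|\le R+\eta\le2R$, so the result is within $(m+2)R/\sqrt K$ of $\E W_0^-$ in $L^2$. Now use \eqref{eq:bias}. \qed

\subsection{Proof of Theorem \ref{thm:step}}

Put $m=q^{96}$, $R=q^{56}\delta$, and $\Delta=2q\delta$. Narrowing gives type $(m,R,\Delta,8\delta/q)$.

For thinning, we have $\Lambda=q^2/4$ and $\lambda\le q$. With $b=q^{20}$,
\[
b+200\lambda\Lambda^3(m/b+bR/\Delta)\le q^{20}+4q^7(q^{76}+q^{75})\le q^{84}.
\]
This gives type $(q^{84},R,\Delta,128\delta/q)$.

For recentering, we have $\Lambda=q^2/64$ and $12\Delta\sqrt{q^{84}\Lambda}=3q^{44}\delta$. This gives type $(q^{84},q^{45}\delta,\Delta,512\delta/q)$.

Since $q'\ge q^{7/8}$ and $q/q'=2^{\lfloor k/8\rfloor}\ge512$, this game is $(q',\delta)$-small. Each of the three overheads is bounded by a fixed power of $q$, and so is their product. \qed

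\section{Proofs of the Results from Section \ref{sec:main}}

\subsection{Proof of Theorem \ref{thm:main}}

We construct $\delta$-estimators for all dyadic powers $\delta$, by induction from coarse to fine. Let $Q(\delta)$ be the worst-case cost over all histories. For $\delta\ge1$, the estimator returns $0$.

Let $\delta<1$, and fix a history $\x$. Let $k_0\ge72$ be minimal with $2^{k_0}\ge T/\delta$. Put $k_{i+1}=\lceil7k_i/8\rceil$ and $q_i=2^{k_i}$. Let $I$ be the first index with $k_I<72$, so that $63\le k_I\le71$.

The original game started at $\x$, with zero offsets, satisfies (R1) and (R2) with error zero. After padding, it is $(q_0,\delta)$-small. Apply Theorem \ref{thm:step} for $i=0,\dots,I-1$, using the $(q_i\delta)$-estimators that have already been constructed. The last game has at most $2^{71\cdot96}$ steps, and it has $R\le2^{71\cdot56}\delta$ and $\eta\le\delta/4$. Proposition \ref{prop:tree}, with an absolute constant $K$, estimates $V(\x)$ to accuracy $\delta$. It uses at most $C_*$ steps of the last game and further operations, where $C_*$ is absolute.

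For $i<I$, we have $k_{i+1}\le7k_i/8+1\le8k_i/9$, and hence $\prod_{i\le l<I}q_l\le q_i^9$. The $i$-th reduction therefore makes at most $C_*q_i^{9c}$ calls to its estimator, steps of the preceding game, and further operations in total. The $k_i$ are distinct and $q_0\le2^{72}T/\delta$. Thus, with an absolute constant $C_1$,
\[
Q(\delta)\le C_1(T/\delta)^{9c}+C_*\sum_{i<I:\ q_i\delta<1}q_i^{9c}\,Q(q_i\delta).
\]
Choose an absolute $p>9c$ with $C_*\sum_{k\ge72}2^{k(9c-p)}\le1/2$. Induction then gives
\[
Q(\delta)\le2C_1T^{9c}\delta^{-p}.
\]
The cost bound follows by taking a dyadic power $\delta\in(\epsilon/2,\epsilon]$.

All sample sizes and scales are dyadic powers with exponents of size $O(\log(2T/\epsilon))$. The algorithm needs only addition, subtraction, comparison, rounding, and multiplication by such powers. Each coin in a test has a success probability in $(\eta/2R)\mathbb Z$, so it can be generated exactly from fair coins. One operation increases the maximal bit length by $O(\log(2T/\epsilon))$, which proves the last assertion. \qed

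\subsection{Proof of Corollary \ref{cor:strat}}

At each date, compute an estimate $\hat V_t$ with mean square error at most $\epsilon^3/(32(T+1))$. The maximizer stops at the first date $\hat\tau$ with $\hat V_t\le g_t+\epsilon/4$, or at $T$. Let $E$ be the event that $\max_t|\hat V_t-V_t|\le\epsilon/4$. Then $\Pb(E^c)\le\epsilon/2$.

Let $\tau$ be the maximizer's time for $V$. On $E$, we have $\hat\tau\le\tau$ and $g_{\hat\tau}\ge V_{\hat\tau}-\epsilon/2$. Hence
\[
J(\hat\tau,\sigma)\ge V_{\hat\tau\wedge\tau\wedge\sigma}-\epsilon/2-\one_{E^c},
\]
and the right side has mean at least $V_0-\epsilon$. The minimizer's rule is the mirror image. \qed

\subsection{Proof of Theorem \ref{thm:nn}}

We write $P$ for quantities bounded by $C d^C$, where $C$ depends only on $\alpha$. Let $T$ be a power of four, to be fixed below, and let $\gamma=T^{-2}$.

\paragraph*{Step 1: A finite game.} Compose $\mu,\Sigma,g,h$ with the projection of $x$ onto $[-1/\gamma,1/\gamma]^d$. This preserves Assumption \ref{ass:nn}(i). The standard moment bound $\E\sup_t|X_t|^4\le P$ shows that $X$ leaves this cube with probability at most $P\gamma$. Thus $\mathcal V$ changes by at most $P\gamma$, and we work with the modified data. Now $\|\Sigma\|_F\le P/\gamma$ everywhere.

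The networks in Assumption \ref{ass:nn}(ii) have polynomially many weights, and the logarithms of their moduli are polynomially bounded from above. Rounding the weights and outputs to polynomially many bits therefore gives Boolean circuits $\hat\mu,\hat\Sigma,\hat g,\hat h$ of size polynomial in $d$ and $T$, with errors at most $2\gamma$. By clipping, we ensure that $0\le\hat g\le\hat h\le1$.

Let $Z_k=\sqrt T(B_{(k+1)/T}-B_{k/T})$. Split $\R$ into $n$ intervals of equal standard Gaussian mass, where $n$ is a power of two. Replace each coordinate of $Z_k$ by a dyadic number within $1/n$ of the conditional mean on its interval, and call the result $\hat Z_k$. The two unbounded intervals contribute $O(n^{-1/2})$ to the mean square error of a coordinate, by the Cauchy--Schwarz inequality. The others have total length $O(\sqrt{\ln n})$ and contribute $O(n^{-1}\ln n)$. Hence $\|\hat Z_k-Z_k\|\le\sqrt d\,\gamma^2$ for some $n=O(\gamma^{-8})$. A circuit of polynomial size samples $\hat Z_k$ from fair coins.

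For $\hat x$ in the grid $\mathbb G=\gamma\mathbb Z^d\cap[-1,1]^d$, put
\[
\hat X_0=\hat x,\qquad\hat X_{k+1}=\hat X_k+\hat\mu(\hat X_k)/T+\hat\Sigma(\hat X_k)\hat Z_k/\sqrt T .
\]
Let $V(\hat x)$ be the value of the game for this chain with obstacles $\hat g(k/T,\cdot)$ and $\hat h(k/T,\cdot)$, and terminal payoff $\hat g(1,\cdot)$. This value is the same in the Brownian filtration at the grid times.

Suppose that $x\in[-1,1]^d$ and $|x-\hat x|_\infty\le\gamma$. Each step of the chain is an Euler step plus a perturbation of $L^2$ norm at most $P\gamma$. By Doob's and Gronwall's inequalities, the maximal distance between $\hat X$ and the Euler scheme started at $x$ has $L^2$ norm at most $PT\gamma$. The strong error of the Euler scheme is at most $PT^{-1/2}$. The oscillation of $X$ over one time step has fourth moment at most $PT^{-2}$. Altogether,
\[
\E\sup_t|X_t-\hat X_{\lceil tT\rceil}|\le PT^{-1/4}.
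\]
Let $\Gamma$ be the largest difference between an obstacle at $(t,X_t)$ and its discrete version at step $\lceil tT\rceil$. Then $\E\Gamma\le PT^{-1/4}$.

Let one player use an optimal strategy of the discrete game, and round the opponent's stopping time up to the grid. The identity of the player who stops can change only when $\sigma<\tau$ is rounded up to $\tau$. In that case the discrete payoff is $\hat g\le\hat h$, which preserves the inequality needed for the maximizer. Each player thus guarantees $V(\hat x)$ up to $\E\Gamma$ in the continuous game. For some $T$ polynomial in $d/\epsilon$, we conclude that
\begin{equation}\label{eq:disc}
|\mathcal V(x)-V(\hat x)|\le\epsilon/2\qquad\text{whenever }|x-\hat x|_\infty\le\gamma .
\end{equation}

\paragraph*{Step 2: A Boolean circuit.} By Theorem \ref{thm:main} with accuracy $\epsilon/4$, a randomized Boolean circuit of size polynomial in $d/\epsilon$ estimates $V(\hat x)$ within $\epsilon/2$ with probability at least $3/4$. The median of $O(\log|\mathbb G|)=O(d\log(2/\gamma))$ independent runs fails with probability less than $1/|\mathbb G|$. Some choice of the random bits therefore succeeds on all of $\mathbb G$. Fixing it gives a deterministic circuit $F$ of polynomial size with $|F-V|\le\epsilon/2$ on $\mathbb G$.

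\paragraph*{Step 3: A network.} Put $\gamma'=\gamma/(2d+1)$. For each shift $j\in\{0,\dots,2d\}$, each coordinate $i$, and each integer $-1/\gamma\le l<1/\gamma$, two ReLU neurons compute
\[
t^j_{i,l}(x)=\clip\big((x_i-l\gamma-j\gamma')/\gamma';0,1\big).
\]
This number is $0$ or $1$ unless $x_i\in(l\gamma+j\gamma',\,l\gamma+(j+1)\gamma')$. These intervals are disjoint for distinct pairs $(l,j)$. Each coordinate thus spoils at most one shift, and at least $d+1$ shifts produce only zeros and ones. Such a shift gives a unary encoding of the point $\hat x\in\mathbb G$ with $\hat x_i=-1+\gamma\sum_lt^j_{i,l}(x)$, and $|\hat x-x|_\infty\le\gamma$.

For each shift, emulate the conversion to binary and the circuit $F$, using $\neg a=1-a$ and $a\wedge b=(a+b-1)^+$. Combine the output bits linearly into a number. By \eqref{eq:disc}, at least $d+1$ of these $2d+1$ numbers are within $\epsilon$ of $\mathcal V(x)$. Their median is therefore within $\epsilon$ as well, and a sorting network computes it exactly with $O(d^2)$ maxima and minima. Carrying values through the layers by $z=z^+-(-z)^+$, as in the network calculus of \cite{KPRS}, gives a network of size polynomial in $d/\epsilon$. \qed

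\end{document}
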